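# The maximum energy of a graph, and Hadamard's determinant problem up to a constant factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the maximum energy of a graph on $n$ vertices is $\frac12n^{3/2}+\frac12n-O(\sqrt n)$. The order of the error term is optimal. We also show that the maximum determinant of an $n\times n$ matrix with entries $\pm1$ is at least $c\,n^{n/2}$ for an absolute constant $c>0$, and is $(1-o(1))n^{n/2}$ when $32\mid n$. Both results are unconditional. They follow from an additive construction that glues Hadamard matrices of different orders at a cost quadratic in the differences of the orders.

## 1. Introduction

The energy $\mathcal E(G)$ of a graph $G$ is the sum of the absolute values of its adjacency eigenvalues. The basic extremal problem is to determine how small and how large it can be. Sharp lower bounds have recently been found. Kumar and Pragada [12] proved $\mathcal E(G)\ge 2(n-\alpha(G))$. Mojallal [14] proved $\mathcal E(G)\ge r+\bar d-1$ for graphs of order $n\ge5$, rank $r$ and average degree $\bar d$.

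This paper treats the other extreme. Let $\mathcal E_{\max}(n)$ be the maximum energy of a graph of order $n$.

### Previous results

Koolen and Moulton [10] proved
$$\mathcal E_{\max}(n)\le \tfrac n2(\sqrt n+1).\tag{1}$$
Equality requires a regular symmetric Hadamard matrix with constant diagonal [8]. It holds, for example, when $n=4m^4$ [9]. The best published lower bound that I know for all large $n$ is due to Nikiforov [15]:
$$\mathcal E_{\max}(n)\ge \tfrac12n^{3/2}-n^{11/10}.$$
This does not determine the second term.

The obstacle is that Hadamard matrices are known in too few orders. The same obstacle arises in Hadamard's problem of estimating $D(n)$, the maximum determinant of an $n\times n$ matrix with entries $\pm1$. Hadamard's inequality gives $D(n)\le n^{n/2}$. If the largest Hadamard order not exceeding $n$ is $n-g$, then Brent, Osborn and Smith [3] proved
$$D(n)\ge(1-o(1))\Big(\frac{2}{\pi e}\Big)^{g/2}n^{n/2}.$$
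So $D(n)\ge c\,n^{n/2}$ was known under the Hadamard conjecture.

However, Hadamard orders are not known to have bounded gaps, or even positive density [7]. Seberry [18] and Craigen [4] constructed Hadamard matrices of order $2^tv$ for every odd $v$, with $t=O(\log v)$. The refinement in [6] gives gaps $O(n^{3/23})$. The survey [20] reports a symmetric version, and a claim by Kolpakov that one can take $t\le 2^{O(3^{\log^*v})}$. Even that bound tends to infinity, so it does not give Theorem 1 or Theorem 2 below. Other relaxations of the Hadamard conjecture, concerning condition numbers [1] and partial Hadamard matrices [21], allow much larger errors than we can afford.

### New results

**Theorem 1.** *For all sufficiently large $n$,*
$$\mathcal E_{\max}(n)\ \ge\ \tfrac n2(\sqrt n+1)-11\sqrt n .$$
*Conversely, if $n\ge3$ and $4\nmid n$, then $\mathcal E_{\max}(n)\le \frac n2(\sqrt n+1)-\frac1{54}\sqrt n$.*

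Corollary 9 gives the corresponding result for graphs of bounded rank.

**Theorem 2.** *There is an absolute constant $c>0$ such that $D(n)\ge c\,n^{n/2}$ for every $n$. If $32\mid n$, then for every $\varepsilon>0$,*
$$D(n)=\big(1-O_\varepsilon(n^{-1/9+\varepsilon})\big)\,n^{n/2}.$$

Both theorems follow from one statement. Write $\|M\|_1=\sum_{u,v}|M_{uv}|$. For an orthogonal matrix $X$ of order $n$, define its *deficiency*
$$\delta(X)=n^{3/2}-\|X\|_1 .$$
Expanding the square gives
$$\sum_{u,v}\big(\sqrt n\,|X_{uv}|-1\big)^2=2\sqrt n\,\delta(X).\tag{2}$$
Thus $\delta(X)\ge0$, with equality exactly when $\sqrt n\,X$ is a Hadamard matrix. The problem of minimizing $\delta$ was studied in [2].

**Theorem 3.** *For every $\varepsilon>0$ and every multiple $n$ of $32$, there is a symmetric orthogonal matrix $X$ of order $n$ with $\delta(X)=O_\varepsilon(n^{7/18+\varepsilon})$.*

What matters is that $7/18<1/2$.

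### Outline

Deleting $d$ rows and columns from a Hadamard matrix loses an amount of order $d\sqrt n$. Section 2 shows that matrices whose orders differ by $d$ can instead be glued together with a loss of order $d^2/\sqrt n$.

Section 3 supplies Hadamard matrices of all relevant orders divisible by a power of two $Q\le n^{\varepsilon}$. To reach other residue classes modulo $Q$, we glue in Paley matrices. Doing this directly would require primes in intervals of length $o(\sqrt n)$, which are not known to exist even under the Riemann hypothesis. Section 4 avoids this by gluing a large rectangular array in which only a few blocks are Paley matrices. The two dimensions of the array can vary independently, so primes in almost all short intervals suffice.

Throughout, a *Hadamard order* is the order of a Hadamard matrix. For $N$ a power of two, $H_N$ is the symmetric Sylvester Hadamard matrix. The all-ones matrix is $J$. The operator, Frobenius and trace norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$.

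## 2. Gluing orthogonal matrices

Suppose the rows and the columns of a matrix are each partitioned into groups. A *cell* is the submatrix formed by one row group and one column group. A nonzero entry is *isolated* if it is the only nonzero entry in its cell.

**Lemma 4.** *Let $a,b$ be Hadamard orders. Let $M$ be an orthogonal matrix whose rows are partitioned into groups of size $b$ and whose columns are partitioned into groups of size $a$. Then there is an orthogonal matrix $X$ of the same order with*
$$\|X\|_1\ge\sqrt{ab}\sum_{M_{uv}\ \mathrm{isolated}}|M_{uv}| .$$
*If $M$ is symmetric and the two partitions coincide, then $X$ can be taken symmetric.*

*Proof.* Let $U$ be block diagonal, with a Hadamard matrix divided by $\sqrt b$ on each row group. Define $V$ likewise for the column groups, and put $X=UMV^{T}$. A cell with a single nonzero entry $\mu$ becomes a cell with $ab$ entries $\pm\mu/\sqrt{ab}$. In the symmetric case take $V=U$. ∎

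**Lemma 5 (gluing).** *Let $a,b$ be Hadamard orders and let $c$ be a positive integer. Let $(d_{ij})$ be an $a\times b$ array of nonnegative integers with all row sums equal and all column sums equal. Let $X_{ij}$ be an orthogonal matrix of order $c+d_{ij}$. Then there is an orthogonal matrix $X$ of order $n=\sum_{i,j}(c+d_{ij})$ with*
$$\delta(X)\le 2\sqrt{ab}\,\sum_{i,j}\Big(\delta(X_{ij})+\frac{d_{ij}^2}{\sqrt c}\Big).$$
*If $a=b$ and $X_{ji}=X_{ij}^T$ for all $i,j$, then $X$ can be taken symmetric.*

*Proof.* Let $M=\bigoplus X_{ij}$. Label its rows, and also its columns, by triples $(i,j,u)$ with $1\le u\le c+d_{ij}$. Call a label *old* if $u\le c$ and *new* otherwise.

Partition the old rows into the groups $\{(i,j,u):1\le j\le b\}$. The number of new rows with second index $j$ does not depend on $j$. So the new rows can also be partitioned into groups containing exactly one row for each $j$.

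Similarly, partition the old columns into the groups $\{(i,j,v):1\le i\le a\}$. Partition the new columns into groups containing exactly one column for each $i$.

Take an old row group $\{(i,j,u):1\le j\le b\}$ and any column group. That column group contains exactly one column with first index $i$, say $(i,j,v)$. The only possibly nonzero entry of the cell is therefore $(X_{ij})_{uv}$. The same argument applies to an old column group and any row group. Hence every nonzero entry of $X_{ij}$ is isolated, except possibly in the $d_{ij}\times d_{ij}$ corner $K_{ij}$ where both labels are new.

Put $m_{ij}=c+d_{ij}$. The inequality $t\le\frac32+\frac12(t-1)^2$ and (2) give
$$\sqrt{m_{ij}}\,\|K_{ij}\|_1\le\tfrac32d_{ij}^2+\sqrt{m_{ij}}\,\delta(X_{ij}).$$
Lemma 4 therefore gives an orthogonal $X$ with
$$\|X\|_1\ge\sqrt{ab}\,\sum_{i,j}\Big(m_{ij}^{3/2}-2\delta(X_{ij})-\frac{3d_{ij}^2}{2\sqrt c}\Big).$$
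By convexity, $\sqrt{ab}\sum m_{ij}^{3/2}\ge n^{3/2}$. This proves the bound.

In the symmetric case, identify column $(i,j,v)$ with row $(j,i,v)$. Then $M$ is symmetric, and the row partition is an admissible column partition. ∎

## 3. Orders divisible by a large power of two

**Proposition 6.** *Fix $0<\varepsilon<1/2$. For every sufficiently large $x$, there are a power of two $Q$ with $16\le Q\le x^{\varepsilon}$ and a multiple $s_0$ of $16$ such that:*

*(a) every positive multiple of $Q$ not exceeding $x$ is a Hadamard order;*

*(b) for every $s\equiv s_0\pmod Q$ with $x/2\le s\le x$, there is a symmetric orthogonal matrix $S$ of order $s$ with $\delta(S)\le1$.*

I claim no novelty for (a). Its proof follows Craigen's idea [4] of combining complementary sequences with anticommuting matrices, together with a greedy double-base expansion as in [5]. The last step of (b) is in the spirit of Miyamoto's construction [13].

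*Proof.* For a real matrix Laurent polynomial $F(z)$, put $F^*(z)=F(z^{-1})^T$.

**Step 1: complementary polynomials.** A Golay pair of length $\ell$ is a pair of polynomials $f,g$ of degree $\ell-1$ with coefficients $\pm1$ and $ff^*+gg^*=2\ell$. Such pairs exist for every length $2^i10^j$ [19].

Since $\log_2 10$ is irrational, the ratio of consecutive numbers of the form $2^i10^j$ tends to $1$. Fix $\gamma>0$. Subtracting the largest possible such number from a sufficiently large integer leaves at most $\gamma$ times that integer. As $\gamma$ is arbitrary, every nonnegative integer up to $x$ is a sum of $o(\log x)$ Golay lengths.

For $1\le w\le x$, apply this to $\lfloor w/2\rfloor$. Add the polynomial $1$ if $w$ is odd, and multiply each polynomial by a suitable power of $z$. We obtain polynomials $f_1,\dots,f_k$ with coefficients in $\{0,\pm1\}$, whose supports partition $\{0,\dots,w-1\}$, such that
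$$\sum_i f_if_i^*=w .$$
By allowing zero polynomials, we may take $k\ge2$ independent of $w$, with $k=o(\log x)$. Put
$$N=2^k,\qquad R=2N,\qquad Q=4R^3,\qquad s_0=2R .$$
Then $Q\le x^\varepsilon$ for large $x$.

**Step 2: proof of (a).** Define matrices indexed by $\{0,1\}^k$ by
$$\Gamma_i=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(i-1)}\otimes\begin{pmatrix}0&1\\0&0\end{pmatrix}\otimes I_2^{\otimes(k-i)} .$$
They satisfy $\Gamma_i\Gamma_j+\Gamma_j\Gamma_i=0$. Also $\Gamma_i\Gamma_j^T+\Gamma_j^T\Gamma_i$ equals $I$ if $i=j$ and $0$ otherwise.

Hence $\phi=\sum f_i\Gamma_i$ satisfies $\phi^2=0$ and $\phi\phi^*+\phi^*\phi=wI$. It follows that
$$G=z^{w-1}(z\phi+\phi^*)$$
satisfies $GG^*=wI$. The support of $G$ is $\{0,\dots,2w-1\}$, and each coefficient is some $\pm\Gamma_i$ or $\pm\Gamma_i^T$.

Let $\bar u$ be the bitwise complement of $u\in\{0,1\}^k$. In each coefficient of $G$, exactly one of the rows $u,\bar u$ is nonzero, and that row has a single nonzero entry, equal to $\pm1$. Let $W$ be block diagonal, with a block $H_2$ on each pair $\{u,\bar u\}$. Then every coefficient of $WG$ has exactly one nonzero entry, equal to $\pm1$, in every row. Consequently
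$$F=WGH_N=\sum_{j=0}^{2w-1}F_jz^j$$
has all $F_j\in\{\pm1\}^{N\times N}$, and $FF^*=RwI$.

Substituting the cyclic shift of order $2w$ for $z$ gives a Hadamard matrix of order $Rw$. This holds for all $w\le x$, which proves (a).

**Step 3: a symmetric matrix with zero diagonal blocks.** Reindex the rows and columns of $F$ by $0,\dots,N-1$, and put
$$L_{uv}(z)=z^{u+Nv}F_{uv}(z^{N^2}).$$
Then $LL^*=L^*L=RwI$. The support of $L$ is $\{0,\dots,\ell-1\}$, where $\ell=2wN^2$. Each of these coefficients has exactly one nonzero entry, equal to $\pm1$. Put
$$\Theta=H_R\begin{pmatrix}0&zL\\ z^{-1}L^*&0\end{pmatrix}H_R .$$
Then $\Theta^*=\Theta$ and $\Theta^2=R^3wI$. The coefficient of $z^j$ in $\Theta$ is a $\pm1$ matrix for $1\le|j|\le\ell$, and is zero otherwise.

Substitute the cyclic shift of order $2\ell+1=R^2w+1$ for $z$. Writing $q=R^3w$, we obtain a symmetric matrix $C$ of order $q+R$ with $C^2=qI$. Its diagonal $R\times R$ blocks are zero, and all its other entries are $\pm1$.

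**Step 4: proof of (b).** Write $s=Qw+s_0=4q+2R$. By Step 2 there is a Hadamard matrix $K$ of order $R^2w$. The symmetric matrix
$$T=\begin{pmatrix}I&K\\K^T&-I\end{pmatrix}\otimes H_R$$
has order $2q$ and satisfies $T^2=(q+R)I$. Thus
$$M=\frac{C}{\sqrt q}\oplus\frac{C}{\sqrt q}\oplus\frac{T}{\sqrt{q+R}}$$
is symmetric and orthogonal of order $s$.

For $i=1,2$, pair the first $q$ indices of the $i$th copy of $C$, in order, with the indices of the $i$th half of $T$. Pair the last $R$ indices of the first copy of $C$ with those of the second copy.

The two diagonal $q\times q$ blocks of $T$ are supported where $C$ vanishes. The last diagonal $R\times R$ block of $C$ is zero. Hence every nonzero entry of $M$ is isolated. Lemma 4 gives a symmetric orthogonal $S$ with
$$\|S\|_1\ge4\big((q+R)\sqrt q+q\sqrt{q+R}\big)\ge8\big(q(q+R)\big)^{3/4}=(s^2-4R^2)^{3/4}.$$
Therefore $\delta(S)\le4R^2/\sqrt s\le1$ for large $x$. ∎

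## 4. Reaching the other residue classes

By Paley [17], $p+1$ is a Hadamard order for every prime $p\equiv3\pmod4$. We use primes $p\equiv3\pmod8$, so that $p+1\equiv4\pmod 8$.

The only deep input is the following standard theorem on primes in almost all short intervals. It is the fixed-modulus case of the results in [11].

**Theorem A.** *Fix $1/6<\theta<1$ and $A>0$. The set of $y\in[Y,2Y]$ for which $(y,y+Y^\theta]$ contains no prime congruent to $3$ modulo $8$ has measure $O(Y/\log^AY)$.*

**Lemma 7.** *For every sufficiently large $x$, there are Hadamard orders $a,b,h$, all congruent to $4$ modulo $8$, with*
$$x^{2/9}\le a\le b\le2x^{2/9},\qquad 0<h-\frac{x}{ab}\le2x^{1/9}+1 .$$

*Proof.* Put $B=x^{2/9}$. Let $\mathcal A$ be the set of numbers $p+1\in[B,2B]$ with $p\equiv3\pmod8$ prime. Then $|\mathcal A|\gg B/\log x$.

Let $\mathcal M=\{ab:a,b\in\mathcal A\}$, and let $\tau$ be the divisor function. Cauchy–Schwarz gives
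$$|\mathcal A|^4\le|\mathcal M|\sum_{m\le4B^2}\tau(m)^2\ll|\mathcal M|\,B^2\log^3x .$$
Hence $|\mathcal M|\gg x^{4/9}/\log^7x$.

The points $y_m=x/m$, for $m\in\mathcal M$, lie in $[x^{5/9}/4,\,x^{5/9}]$. Any two of them differ by at least $x/(16B^4)=x^{1/9}/16$.

Suppose that none of the intervals $(y_m,y_m+2x^{1/9}]$ contains a prime congruent to $3$ modulo $8$. Then neither does $(y,y+x^{1/9}]$ for any $y$ in
$$\bigcup_{m\in\mathcal M}\big[y_m,\ y_m+x^{1/9}/16\big).$$
This is a subset of $[x^{5/9}/4,\,2x^{5/9}]$ of measure $\gg x^{5/9}/\log^7x$. That contradicts Theorem A, applied with $\theta=1/5$, $A=8$ and $Y\in\{x^{5/9}/4,\,x^{5/9}/2,\,x^{5/9}\}$.

So one of the intervals contains such a prime $p$. Take $h=p+1$. ∎

The next lemma builds the array for Lemma 5.

**Lemma 8.** *Let $Q\ge8$ be a power of two. Let $a,b,d$ be positive integers congruent to $4$ modulo $8$, with $100Q(Q+d)\le a\le b\le2a$. For every integer $k$ with $2Q\le k<3Q$, there is an $a\times b$ array $(d_{ij})$ such that:*

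- *every row sum is $bk$ and every column sum is $ak$;*
- *at most $3Qa$ entries equal $d$;*
- *every other entry is a multiple of $Q$ in $[0,28Q^2]$.*

*Proof.* We first choose the positions of the entries $d$. Since $d/4$ is odd, there is an integer $\lambda$ with $\lambda d/4\equiv k\pmod Q$. Choose $r,s\in[1,Q]$ with $r\equiv\lambda b/4$ and $s\equiv\lambda a/4\pmod Q$. Then $ar\equiv bs\pmod Q$ and $|ar-bs|\le2aQ$.

Start with $r_i=r$ for $i\le a$ and $s_j=s$ for $j\le b$. On the side with the smaller total, add $Q$ at most twice to each term until the totals agree. We obtain $1\le r_i,s_j\le3Q$ with
$$dr_i\equiv bk,\qquad ds_j\equiv ak\pmod Q.\tag{3}$$

By the Gale–Ryser theorem, there is a set $E$ of positions with $r_i$ positions in row $i$ and $s_j$ in column $j$, provided that the sum of any $t$ of the $r_i$ is at most $\sum_j\min(s_j,t)$. This is clear for $t\ge3Q$. For $1\le t<3Q$ it follows from $9Q^2\le b$. So $E$ exists, and $|E|\le3Qa$.

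Next consider the real array
$$Z_{ij}=\frac1Q\Big(k-\frac{dr_i}{b}-\frac{ds_j}{a}+\frac{d|E|}{ab}\Big).$$
Its entries lie in $(1,4)$, because $9Qd/a<1$. Its row sums are $(bk-dr_i)/Q$ and its column sums are $(ak-ds_j)/Q$. These are integers by (3). By the integrality theorem for network flows, we can round each entry up or down while preserving all these sums. So we may assume $Z_{ij}\in\{1,2,3,4\}$.

We now make $Z$ vanish on $E$. While some $(i,j)\in E$ has $Z_{ij}>0$, choose $(i',j')$ with
$$Z_{i'j'}>0,\qquad (i,j')\notin E,\qquad (i',j)\notin E .$$
Decrease $Z_{ij}$ and $Z_{i'j'}$ by one, and increase $Z_{ij'}$ and $Z_{i'j}$ by one.

Each step preserves the row and column sums and reduces the sum over $E$. There are therefore at most $12Qa$ steps, and at most $24Qa$ entries are zero at any time. The two conditions involving $E$ exclude at most $3Q(a+b)\le9Qa$ choices of $(i',j')$. Since $33Qa<ab$, a choice always exists.

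An entry increases only when we treat a position of $E$ in its row or column. This happens at most $24Q$ times, so finally $0\le Z_{ij}\le28Q$. Put $d_{ij}=d$ on $E$, and $d_{ij}=QZ_{ij}$ elsewhere. ∎

## 5. Proof of Theorem 3

We may assume that $\varepsilon<1/9$ and that $n$ is large. Put $x=n/4$. Take $Q\le x^{\varepsilon/4}$ and $s_0$ from Proposition 6, and take $a,b,h$ from Lemma 7. Define
$$c=Q\Big\lfloor\frac{x}{abQ}\Big\rfloor,\qquad d=h-c .$$
Then $c\asymp x^{5/9}$, $0<d\le3x^{1/9}$ and $d\equiv4\pmod8$. In particular, $a,b,d,Q$ satisfy the hypotheses of Lemma 8.

The number $ab$ is an odd multiple of $16$, and $16$ divides $n/2-s_0$. So we can choose an integer $k\in[2Q,3Q)$ such that
$$m:=ab(c+k)\equiv n/2-s_0\pmod Q .$$
By the choice of $c$, we have $0<m-x\le3Qab$.

**First gluing.** Take the array $(d_{ij})$ from Lemma 8. Each number $c+d_{ij}$ is either $h$ or a multiple of $Q$ not exceeding $x$, so it is a Hadamard order. Apply Lemma 5 to normalized Hadamard matrices of these orders. We obtain an orthogonal matrix $Y$ of order $m$ with
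$$\delta(Y)\ll\sqrt{\frac{ab}{c}}\,\big(Qad^2+abQ^4\big)\ll x^{-1/18}\cdot Q^4x^{4/9}=Q^4x^{7/18}.$$

**Second gluing.** Put $s=n/2-m$. Then $s\equiv s_0\pmod Q$, $x/2\le s\le x$, and $0<m-s\le6Qab$. Proposition 6(b) gives a symmetric orthogonal $S$ of order $s$ with $\delta(S)\le1$.

Apply the symmetric case of Lemma 5, with base order $s$, to the $2\times2$ array
$$X_{11}=X_{22}=S,\qquad X_{12}=Y,\qquad X_{21}=Y^T .$$
The result is a symmetric orthogonal matrix $X$ of order $2(s+m)=n$ with
$$\delta(X)\ll1+Q^4x^{7/18}+\frac{(Qab)^2}{\sqrt x}\ll n^{7/18+\varepsilon}.\qquad∎$$

We record a consequence for later use. Let $X$ be as in Theorem 3. Let $\operatorname{sgn}X$ be the matrix of signs of its entries, with $\operatorname{sgn}0=1$. By (2),
$$\|\operatorname{sgn}X-\sqrt n\,X\|_F^2=2\sqrt n\,\delta(X)=o(n).\tag{4}$$

## 6. Maximum energy

### The lower bound in Theorem 1

Let $m=n+g$ be a multiple of $32$, with $0\le g\le31$. Take $X$ of order $m$ from Theorem 3, so that $\delta(X)=o(\sqrt n)$.

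Let $U$ be the leading $n\times n$ principal submatrix of $X$. Then $\|U\|\le1$. Every row and column of $X$ has $\ell^1$-norm at most $\sqrt m$, so
$$\|U\|_1\ge m^{3/2}-\delta(X)-2g\sqrt m\ge n^{3/2}-\big(\tfrac g2+o(1)\big)\sqrt n .$$

Let $H$ be $\operatorname{sgn}U$ with every diagonal entry replaced by $-1$. Then $A=(J+H)/2$ is the adjacency matrix of a graph $G$ of order $n$.

By (4), applied in order $m$, we have $\|H\|\le(1+o(1))\sqrt n$. By (4) and Cauchy–Schwarz, we also have $\sum_u|X_{uu}|\le(1+o(1))\sqrt n$. Hence
$$\|H\|_*\ge\operatorname{tr}(HU)\ge\|U\|_1-2\sum_u|X_{uu}|\ge n^{3/2}-\big(\tfrac g2+2+o(1)\big)\sqrt n .$$

Let $e=\mathbf 1/\sqrt n$ and $\Pi=I-ee^T$. The matrix $H-\Pi H\Pi=ee^TH+\Pi Hee^T$ has trace norm at most $2\|H\|$. Passing to diagonal blocks does not increase the trace norm. Therefore
$$2\mathcal E(G)=\|J+H\|_*\ge e^T(J+H)e+\|\Pi H\Pi\|_*\ge n+\|H\|_*-3\|H\| .$$
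It follows that
$$\mathcal E(G)\ge\tfrac n2(\sqrt n+1)-\big(\tfrac g4+\tfrac52+o(1)\big)\sqrt n .$$
Since $\frac{31}4+\frac52<11$, the lower bound follows.

### The upper bound in Theorem 1

Let $n\ge3$ with $4\nmid n$, and let $A$ be the adjacency matrix of any graph $G$ of order $n$. Let $\sigma_1,\dots,\sigma_n$ be the singular values of the $\pm1$ matrix $H=2A-J$.

If $n$ is odd, no two rows of $H$ are orthogonal. If $n\equiv2\pmod4$, no three rows are pairwise orthogonal. In that case, Mantel's theorem gives at least $n(n-2)/2$ ordered pairs of distinct rows whose inner product has absolute value at least $2$. In both cases,
$$\sum_i(\sigma_i^2-n)^2=\|H^2-nI\|_F^2\ge n(n-1).$$

Put
$$\Sigma=\sum_i(\sigma_i-\sqrt n)^2=2\sqrt n\,\big(n^{3/2}-\|H\|_*\big).$$
If some $\sigma_i\ge2\sqrt n$, then $\Sigma\ge n$. Otherwise $(\sigma_i+\sqrt n)^2\le9n$ for every $i$, and so $\Sigma\ge(n-1)/9\ge2n/27$. Thus $\|H\|_*\le n^{3/2}-\sqrt n/27$. The inequality $2\mathcal E(G)\le n+\|H\|_*$ completes the proof. ∎

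### Energy and rank

Theorem 1 also gives the upper counterpart of the rank bound in [14].

**Corollary 9.** *Let $\mathcal E_{\max}(n,r)$ be the maximum energy of a graph of order $n$ and rank at most $r$. For all sufficiently large $r$ and all $n\ge r^2$,*
$$\frac{\sqrt r+1}{2}-\frac{12}{\sqrt r}\ \le\ \frac{\mathcal E_{\max}(n,r)}{n}\ \le\ \frac{\sqrt r+1}{2}.$$

*Proof.* The upper bound is known [16]. Indeed, $\sum\lambda_i^2=n\bar d\le n\lambda_1$, so two applications of Cauchy–Schwarz give
$$\mathcal E(G)\le\lambda_1+\sqrt{(r-1)\lambda_1(n-\lambda_1)}\le\tfrac n2(1+\sqrt r).$$

For the lower bound, take a graph of order $r$ with maximum energy. Replace each vertex by $\lfloor n/r\rfloor$ nonadjacent twins, and add isolated vertices to reach order $n$. The new graph has rank at most $r$ and energy $\lfloor n/r\rfloor\,\mathcal E_{\max}(r)$. Now apply Theorem 1 and the inequalities $\mathcal E_{\max}(r)\le r^{3/2}\le n/\sqrt r$. ∎

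## 7. Proof of Theorem 2

### Multiples of 32

Let $m$ be a large multiple of $32$. Take $X$ of order $m$ from Theorem 3, with $\varepsilon<1/9$, and put $H=\operatorname{sgn}X$. Write the singular values of $H$ as $\sqrt m\,(1+t_i)$.

From $\|H\|_F^2=m^2$ we get $\sum t_i^2=-2\sum t_i$. From $\|H\|_*\ge\operatorname{tr}(HX)=\|X\|_1$ we get $\sum t_i\ge-\delta(X)/\sqrt m$. In particular, $\max|t_i|=o(1)$.

Since $\log(1+t)\ge t-t^2$ for $|t|\le\frac12$,
$$\log\frac{|\det H|}{m^{m/2}}\ \ge\ 3\sum_i t_i\ \ge\ -\frac{3\,\delta(X)}{\sqrt m}=-O_\varepsilon(m^{-1/9+\varepsilon}).$$
Together with Hadamard's inequality, this proves the second assertion.

### All orders

Write $n=m+g$ with $32\mid m$ and $1\le g\le31$, and let $H$ be as above. We adapt the random bordering of [3].

By (4), $\|\sqrt m\,H^{-1}-X\|=o(1)$, and all entries of $X$ are uniformly $o(1)$. So, uniformly, each row of $\sqrt m\,H^{-1}$ has Euclidean norm $1+o(1)$ and entries $o(1)$.

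Let $\xi_1,\dots,\xi_g$ be independent uniformly random vectors in $\{\pm1\}^m$. Put $\zeta_i=\operatorname{sgn}(H^{-1}\xi_i)$. Border $H$ with the columns $\xi_j$, the rows $\zeta_i^T$ and the corner $J_g$. The resulting $\pm1$ matrix has absolute determinant
$$|\det H|\,|\det(P-J_g)|,\qquad\text{where }P_{ij}=\zeta_i^TH^{-1}\xi_j .$$

The entries of $P$ have three properties.

1. Always $|P_{ij}|\le m\|H^{-1}\|=O(\sqrt m)$.
2. For $i\ne j$, independence gives $\mathbb E P_{ij}^2=\mathbb E\|\zeta_i^TH^{-1}\|^2=O(1)$.
3. The diagonal entries $P_{ii}=\|H^{-1}\xi_i\|_1$ are independent, and $\mathbb EP_{ii}=(1+o(1))\sqrt{2m/\pi}$.

For the last estimate, apply Lindeberg's central limit theorem to each coordinate of $\sqrt m\,H^{-1}\xi_i$. The second moments are bounded, so the absolute first moments converge as well, uniformly in the coordinate.

Expand $\det(P-J_g)$. Each term other than $\prod_i P_{ii}$ contains an off-diagonal entry of $P$ or an entry of $J_g$. By properties 1 and 2, its expectation is $O(m^{(g-1)/2})$. Hence
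$$\mathbb E\det(P-J_g)=(1+o(1))(2m/\pi)^{g/2}.$$
Some outcome is at least this large, so
$$D(n)\ge(1-o(1))\,m^{m/2}\Big(\frac{2m}{\pi}\Big)^{g/2}=(1-o(1))\Big(\frac{2}{\pi e}\Big)^{g/2}n^{n/2}.$$
Therefore
$$\liminf_{n\to\infty}\frac{D(n)}{n^{n/2}}\ge\Big(\frac2{\pi e}\Big)^{31/2}.$$
Since $D(n)>0$ for every $n$, the first assertion follows. ∎

**Remark.** The construction gives nearly Hadamard matrices. It does not prove that exact Hadamard orders have bounded gaps, and it does not decide for which $n$ equality holds in (1). The constants $11$, $1/54$ and $32$ have not been optimized.
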